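\documentclass[a4paper]{amsart}

\title{Dixmier's problem for Roelcke-precompact non-archimedean Polish groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\Ki}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Sim}{Sim}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}      \newtheorem{theo}{Theorem}[section]
\theoremstyle{plain}      \newtheorem{lem}[theo]{Lemma}
\theoremstyle{plain}      \newtheorem{coro}[theo]{Corollary}
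\theoremstyle{plain}      \newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition} \newtheorem{defi}[theo]{Definition}
\theoremstyle{definition} \newtheorem{rem}[theo]{Remark}
\theoremstyle{plain}      \newtheorem{fact}{Fact}
\theoremstyle{plain}      \newtheorem{main}{Theorem}

\begin{document}

\begin{abstract}
Dixmier asked whether a group must be amenable if all its uniformly bounded Hilbert space representations are unitarizable. The answer was recently shown to be positive for discrete groups. We prove that it is negative for closed subgroups of $S_\infty$. The homeomorphism group of the Cantor set is not amenable, but each of its continuous representations bounded by $c$ is unitarized by an operator of condition number at most $c^4$. This bound is optimal for every $c$, so the group has similarity degree exactly $4$. The same holds for every non-amenable Roelcke-precompact non-archimedean Polish group that satisfies a relative form of Neumann's covering lemma. On the other hand, the automorphism group of Hrushovski's $\aleph_0$-categorical sparse graph is not unitarizable.
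\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

When does a bounded group of operators on a Hilbert space preserve an equivalent inner product? The classical way to find one is to average with an invariant mean. In this paper we find one for groups on which no such mean exists.

By a \textit{representation} of a topological group $G$ we mean a strongly continuous morphism $\pi$ from $G$ to the invertible operators on a complex Hilbert space. It is \textit{uniformly bounded} if $|\pi| = \sup_g \|\pi(g)\|$ is finite. It is \textit{unitarizable} if $S\pi(\cdot)S^{-1}$ is unitary for some invertible operator $S$. We write $\Sim(\pi)$ for the infimum of $\|S\|\,\|S^{-1}\|$ over such $S$, with $\inf\emptyset=\infty$, and we set
$$s_G(c) = \sup\{\Sim(\pi) : |\pi|\leq c\} \qquad (c\geq 1).$$
The group $G$ is \textit{unitarizable} if all its uniformly bounded representations are. It is \textit{amenable} if each continuous affine action of $G$ on a non-empty compact convex set has a fixed point.

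Day and Dixmier \cite{Day,Dix} showed that amenable groups are unitarizable, with $s_G(c)\leq c^2$, and Dixmier asked about the converse. Pisier \cite{Pis99} introduced the \textit{similarity degree} of $G$, the infimum of the exponents $\alpha$ such that $s_G(c)=O(c^\alpha)$. He proved that a discrete group of degree less than $3$ is amenable. His survey \cite{Pis05} records the extension of this result to locally compact groups, and the absence of any example of finite degree greater than $2$. After partial results, notably \cite{EM,MO}, the discrete case was settled in 2026: a unitarizable discrete group is amenable \cite{OAI}. In particular, no discrete group has finite degree greater than $2$.

Both questions make sense for any topological group, but they degenerate when representations are lacking. For instance, $\Homeo_+(\mathbb{S}^1)$ is not amenable, and it follows from \cite{Meg} that all its uniformly bounded representations are trivial. This cannot happen for \textit{non-archimedean} groups, those in which the open subgroups form a basis at the identity, because the unitary representations $\ell^2(G/U)$ with $U$ open determine the topology. The non-archimedean Polish groups are the closed subgroups of $S_\infty$, and they include all countable discrete groups.

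A non-archimedean group $G$ is \textit{Roelcke-precompact} if each open subgroup has finitely many double cosets in $G$. Automorphism groups of $\aleph_0$-categorical structures have this property. One of them is $\Homeo(2^\N)$, the automorphism group of the countable atomless Boolean algebra. Tsankov \cite{Tsa} classified the unitary representations of these groups. We show that they provide a negative answer to Dixmier's question, and examples of intermediate similarity degree.

\begin{main}\label{Cantor_Intro}
The group $G=\Homeo(2^\N)$ is unitarizable and not amenable. More precisely,
$$s_G(c)=c^4 \qquad \text{for every } c\geq 1.$$
The same formula holds for every non-amenable group $G=\Aut(\M)$, where $\M$ is $\aleph_0$-categorical, has no algebraicity and weakly eliminates imaginaries.
\end{main}

The second statement applies for example to the random partial order \cite{KS,JT}. We know of no earlier example of a topological group of finite similarity degree greater than $2$.

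Amenability is replaced in the proof by a covering property. A lemma of B.\,H.~Neumann \cite{Neu} says that a group is never a finite union of cosets of subgroups of infinite index. Call a set $Y\subseteq G$ \textit{thin} if there are open subgroups $V\leq U$ with $[U:V]=\infty$, and an integer $r$, such that each of the sets $Y\cap gU$ is covered by $r$ left cosets of $V$. We say that $G$ has the \textit{relative Neumann property} if it is not a finite union of thin sets. Neumann's lemma corresponds to the case where $U$ is always equal to $G$.

\begin{main}\label{Upper_Intro}
Let $G$ be a Roelcke-precompact non-archimedean Polish group with the relative Neumann property. Then $s_G(c)\leq c^4$ for every $c\geq 1$.
\end{main}

The matching lower bound does not need Roelcke-precompactness.

\begin{main}\label{Lower_Intro}
Let $G$ be a non-amenable non-archimedean group. Then $s_G(c)\geq c^4$ for every $c\geq 1$.
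\end{main}

Finally, the covering hypothesis cannot be dropped from Theorem \ref{Upper_Intro}. Call a graph \textit{sparse} if it has an orientation with bounded out-degrees.

\begin{main}\label{Sparse_Intro}
Let $G$ be a Roelcke-precompact non-archimedean Polish group. Suppose that $G$ acts continuously, with finitely many orbits of vertices, on a non-empty sparse graph in which all degrees are infinite. Then $G$ is not unitarizable.
\end{main}

Hrushovski's $\aleph_0$-categorical constructions provide such graphs. Evans, Hubi\v{c}ka and Ne\v{s}et\v{r}il \cite{EHN} proved that no $\aleph_0$-categorical expansion of them has an amenable automorphism group. Theorem \ref{Sparse_Intro} strengthens this conclusion.

Several of our tools come from earlier work. The fact that smooth matrix coefficients take finitely many values is the main observation behind \cite{Tsa}. Lemmas \ref{idem} and \ref{blocks} adapt arguments for unitary representations from \cite{Tsa} and from the work of Ben Yaacov, Ibarluc\'ia and Tsankov \cite{BIT}, who showed that the Hilbert compactification of these groups is an inverse semigroup. The new step is Proposition \ref{orth}, which makes such arguments available without an invariant inner product. The representation in Theorem \ref{Sparse_Intro} is built from a derivation, as in \cite{BF,EM}.

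The paper has four sections. Section \ref{Prelim} collects the facts we need about uniformly bounded representations and boundaries. Theorem \ref{Upper_Intro} is proved in section \ref{Upper} and Theorem \ref{Lower_Intro} in section \ref{Lower}. The last section contains the examples and the proofs of Theorems \ref{Cantor_Intro} and \ref{Sparse_Intro}.

\section{Preliminaries}\label{Prelim}

In this section and the next, $G$ is a Roelcke-precompact non-archimedean Polish group and $\pi$ is a representation of $G$ on $\Hi$ with $|\pi|\leq c$. Open subgroups of $G$ are again Roelcke-precompact. We write $g\xi$ for $\pi(g)\xi$. Let $\Sigma$ be the closure of $\pi(G)$ in the weak operator topology. It is compact, and it is a semigroup because composition is separately continuous.

We will use the $G$-invariant equivalent norm
$$\|\xi\|_G=\sup_{g\in G}\|g\xi\|.$$
Since $\|g\xi\|\geq c^{-1}\|\xi\|_G$ for all $g$, the parallelogram identity gives
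$$\Big\|\frac{\xi+\eta}{2}\Big\|_G^2+c^{-2}\Big\|\frac{\xi-\eta}{2}\Big\|_G^2\leq\frac{\|\xi\|_G^2+\|\eta\|_G^2}{2}.$$
Hence this norm is uniformly convex.

\begin{defi}
A vector $\xi\in\Hi$ is \textit{smooth} if it is fixed by an open subgroup. A functional $\psi\in\Hi^*$ is \textit{smooth} if $\psi\circ\pi(u)=\psi$ for all $u$ in some open subgroup. We write $\Hi^U$ for the space of $U$-fixed vectors.
\end{defi}

\begin{lem}\label{smooth}
\;
\begin{enumerate}
\item If a closed subspace of $\Hi$ is invariant under an open subgroup, then its smooth vectors are dense in it.
\item Smooth functionals separate the points of $\Hi$.
\item If $\eta$ and $\psi$ are smooth, then $\{\psi(s\eta) : s\in\Sigma\}$ is finite.
\end{enumerate}
\end{lem}

\begin{proof}
A non-empty closed convex set that is invariant under a subgroup $U$ contains a $U$-fixed point, namely its unique element of least $\|\cdot\|_G$-norm. This does not use continuity, so it also applies to the dual action on $\Hi^*$.

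For Item 1, apply this to the closed convex hull of $U\xi$, where $U$ is an open subgroup small enough for $U\xi$ to have small diameter. For Item 2, let $\zeta\neq 0$. Choose $\varphi\in\Hi^*$ with $\varphi(\zeta)=1$, and an open subgroup $U$ with $\re\varphi(u\zeta)\geq 1/2$ for all $u\in U$. The closed convex hull of $\varphi\circ\pi(U)$ contains a $U$-fixed functional $\psi$, and $\re\psi(\zeta)\geq 1/2$.

For Item 3, the map $g\mapsto\psi(g\eta)$ is constant on the double cosets of an open subgroup. Its range is therefore finite, and passing to weak limits adds no new values.
\end{proof}

The next statement is the Jacobs--de Leeuw--Glicksberg decomposition \cite{dLG}. It holds for arbitrary groups thanks to the Ryll-Nardzewski fixed point theorem; see \cite[Ch.~6]{BJM}.

\begin{fact}\label{JdLG}
Let $\Gamma$ be a bounded group of operators on a reflexive Banach space. The weak operator closure of $\Gamma$ contains a projection that commutes with $\Gamma$ and whose range is the set of vectors with relatively norm-compact orbit. This range is the closed span of the finite dimensional $\Gamma$-invariant subspaces.
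\end{fact}

For an open subgroup $U$ of $G$, let $f_U\in\Sigma$ be this projection for $\Gamma=\pi(U)$.

\begin{lem}\label{fU}
Let $U$ be an open subgroup of $G$. Then $f_V=f_U$ for every open subgroup $V\leq U$ of finite index. The range of $f_U$ is the closed span of the spaces $\Hi^V$ for such $V$.
\end{lem}

\begin{proof}
The projections $f_V$ and $f_U$ have the same range. They commute, since $f_V$ is a weak limit of elements of $\pi(U)$. So they are equal, and in particular $\Hi^V$ lies in the range of $f_U$.

By Lemma \ref{smooth}, the action of $U$ on a finite dimensional invariant subspace has open kernel. An open normal subgroup of a Roelcke-precompact group has finite index. The second claim now follows from Fact \ref{JdLG}.
\end{proof}

Two more classical results will be used in section \ref{Lower}. The first is the permutation form of Neumann's lemma \cite{BBMN}. The second is the existence of a non-trivial minimal strongly proximal flow \cite[Ch.~III]{Gla}.

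\begin{fact}\label{Neumann}
If a group acts transitively on an infinite set, then every finite subset has infinitely many pairwise disjoint translates.
\end{fact}

\begin{fact}\label{boundary}
Every non-amenable topological group acts continuously on an infinite compact Hausdorff space $Z$ in such a way that the weak* closure of the orbit of any Radon probability measure on $Z$ contains all Dirac masses.
\end{fact}

\section{Unitarization without invariant means}\label{Upper}

We first find an equivalent inner product, not yet invariant, for which all the projections $f_U$ are orthogonal. These projections then split $\Hi$ into blocks permuted by $G$. On a single block, we will only have to average over a compact group.

The following lemma converts approximate invariance of a functional into a statement about cosets.

\begin{lem}\label{round}
Let $U$ be an open subgroup of $G$, and let $\varphi\in\Hi^*$ be a functional that is not identically zero on $\ker f_U$. There are $\delta>0$, an open subgroup $V\leq U$ of infinite index and a finite set $F\subseteq U$ such that
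$$\{u\in U : \|\varphi\circ\pi(u)-\varphi\|<\delta\}\subseteq FV.$$
\end{lem}

\begin{proof}
Put $J(\theta)=\re\varphi(\theta)-\|\theta\|_G^2$. By Lemma \ref{smooth}, there is a smooth $\eta\in\ker f_U$ with $\varphi(\eta)\neq 0$. After multiplying $\eta$ by a small scalar, we may assume $J(\eta)>0$. Let $\Omega$ be the weak closure of $U\eta$. It is a weakly compact $U$-invariant subset of $\ker f_U$.

We claim that every sequence $(\theta_n)$ in $\Omega$ with $J(\theta_n)\to\sup_\Omega J$ has a norm convergent subsequence. Pass to a subsequence converging weakly to some $\theta\in\Omega$. Then $\varphi(\theta_n)\to\varphi(\theta)$, so the numbers $\|\theta_n\|_G$ converge, and their limit is at least $\|\theta\|_G$. A strict inequality would give $J(\theta)>\sup_\Omega J$. Hence $\|\theta_n\|_G\to\|\theta\|_G$, and the claim follows from uniform convexity.

In particular, $J$ attains its maximum on $\Omega$ at some $\zeta$, and $\zeta\neq 0$ because $J(\zeta)>0$. Choose a smooth functional $\psi$ with $\psi(\zeta)\neq 0$. By Lemma \ref{smooth}, the set $\psi(\Omega)$ is finite. So there is $\gamma>0$ such that, for $\theta,\theta'\in\Omega$,
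\begin{equation}\label{gap}
\|\theta-\theta'\|<\gamma \quad\Longrightarrow\quad \forall u\in U,\ \psi(u\theta)=\psi(u\theta').
\end{equation}
Define
$$V=\{v\in U : \forall u\in U,\ \psi(uv\zeta)=\psi(u\zeta)\}.$$
This is a subgroup, being the stabilizer of a function on $U$ under right translation. It is open by \eqref{gap}. If it had finite index in $U$, then $f_U=f_V$ would lie in the weak closure of $\pi(V)$, and we would get $\psi(\zeta)=\psi(f_U\zeta)=0$. So the index is infinite. Moreover, \eqref{gap} shows that
\begin{equation}\label{sep}
u_1V\neq u_2V\quad\Longrightarrow\quad\|u_1\zeta-u_2\zeta\|\geq\gamma.
\end{equation}

Suppose that no $\delta$ and $F$ work for this $V$. Then there are elements $u_n\in U$ in pairwise distinct left cosets of $V$ with $\|\varphi\circ\pi(u_n)-\varphi\|\to 0$. As $\|\cdot\|_G$ is invariant, $J(u_n\zeta)\to J(\zeta)$. By the claim, $(u_n\zeta)$ has a norm convergent subsequence, which contradicts \eqref{sep}.
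\end{proof}

Let $G$ act on the inner products of $\Hi$ by $(g\cdot q)(\xi,\eta)=q(g^{-1}\xi,g^{-1}\eta)$. The orbit closure of the original inner product is compact for pointwise convergence. Fix a minimal non-empty closed invariant subset $Q$ of it. Every $q\in Q$ satisfies
\begin{equation}\label{bounds}
c^{-2}\|\xi\|^2\leq q(\xi,\xi)\leq c^2\|\xi\|^2 \qquad\text{and}\qquad q(g\xi,g\xi)\leq c^2q(\xi,\xi)
\end{equation}
for all $\xi$ and $g$. Indeed, these are closed conditions and they hold on the orbit.

\begin{prop}\label{orth}
Assume that $G$ has the relative Neumann property. Then $f_U$ is a $q$-orthogonal projection for every open subgroup $U$ and every $q\in Q$.
\end{prop}

\begin{proof}
By Lemma \ref{fU}, it suffices to show that $\Hi^U$ is $q$-orthogonal to $\ker f_U$, for all $U$ and $q$. Fix $U$ and $\xi\in\Hi^U$, and put $\varphi_q=q(\cdot,\xi)$. The map $q\mapsto\varphi_q$ is continuous from $Q$ to $\Hi^*$ with its weak topology, and
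\begin{equation}\label{equiv}
\varphi_{u^{-1}\cdot q}=\varphi_q\circ\pi(u)\qquad(u\in U).
\end{equation}

Suppose that the open set of those $q$ for which $\varphi_q$ does not vanish on $\ker f_U$ is non-empty. The function $q\mapsto\|\varphi_q\|$ is lower semi-continuous on the compact space $Q$. By Baire's theorem, it has a point of continuity $q_0$ in this open set. Since $\Hi^*$ is a Hilbert space, $q\mapsto\varphi_q$ is norm continuous at $q_0$. Let $\delta,V,F$ be given by Lemma \ref{round} for $\varphi=\varphi_{q_0}$. Choose an open neighborhood $O$ of $q_0$ in $Q$ on which $\|\varphi_q-\varphi\|<\delta/(1+c)$, and set
$$Y=\{g\in G : g^{-1}\cdot q_0\in O\}.$$

We show that $Y$ is thin. Let $g\in Y$ and $u\in U$ with $gu\in Y$. Put $q=g^{-1}\cdot q_0$. Both $q$ and $u^{-1}\cdot q$ lie in $O$, so by \eqref{equiv},
$$\|\varphi\circ\pi(u)-\varphi\|\leq c\,\|\varphi-\varphi_q\|+\|\varphi_{u^{-1}\cdot q}-\varphi\|<\delta.$$
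Thus $Y\cap gU\subseteq gFV$ for every $g\in Y$, as required.

By minimality and compactness, $Q=h_1O\cup\dots\cup h_nO$ for some $h_1,\dots,h_n\in G$. It follows that $G=Yh_1^{-1}\cup\dots\cup Yh_n^{-1}$. Each set $Yh_i^{-1}$ is thin, with respect to the subgroups $h_iVh_i^{-1}\leq h_iUh_i^{-1}$. This contradicts the relative Neumann property.
\end{proof}

For the rest of the section, assume that $G$ has the relative Neumann property and fix $q\in Q$. Let $\E$ be the set of projections in $\Sigma$ that are orthogonal for \textit{every} inner product in $Q$. It contains the identity and all the $f_U$, and it is invariant under conjugation by $\pi(G)$.

\begin{lem}\label{idem}
$\E$ is a weakly compact commutative semigroup.
\end{lem}

\begin{proof}
We first show that if $s\in\Sigma$ is a positive contraction for $q$, then $s$ is a projection. Let $e$ be the spectral projection of $s$ at $1$, and let $\eta,\psi$ be smooth. By the spectral theorem, there is a complex measure $m$ on $[0,1]$ with no atom at $1$ such that
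$$\psi(s^n\eta)-\psi(e\eta)=\int t^n\,dm(t)\qquad(n\geq 1).$$
This sequence tends to $0$, and it takes finitely many values by Lemma \ref{smooth}. So it vanishes from some $n_0$ on. By the Weierstrass theorem, the measure $t^{n_0}\,dm(t)$ is zero, hence $m$ is concentrated at $0$. Taking $n=1$ gives $\psi(s\eta)=\psi(e\eta)$. By Lemma \ref{smooth}, $s=e$.

A weak limit of elements of $\E$ lies in $\Sigma$ and is a positive contraction for every inner product in $Q$. Hence $\E$ is weakly closed. Now let $e,f\in\E$. Then $efe\in\Sigma$ is a positive contraction, so it is a projection. With adjoints taken for $q$, the operator $x=fe-efe$ satisfies $x^*x=efe-(efe)^2=0$. Therefore $fe=efe$ is self-adjoint, so $fe=ef$, and this product belongs to $\E$.
\end{proof}

For a map $\chi\colon\E\to\{0,1\}$, let
$$\Hi_\chi=\{\xi\in\Hi : \forall e\in\E,\ e\xi=\chi(e)\xi\}.$$
We call the non-zero spaces $\Hi_\chi$ the \textit{blocks} of $\pi$. They are pairwise $q$-orthogonal, and $G$ permutes them.

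\begin{lem}\label{blocks}
\;
\begin{enumerate}
\item The blocks span a dense subspace of $\Hi$.
\item Let $\Ki$ be a block and $L=\{g\in G : g\Ki=\Ki\}$. Every vector of $\Ki$ has a relatively compact $L$-orbit.
\end{enumerate}
\end{lem}

\begin{proof}
The $q$-orthogonal projection onto $\Hi_\chi$ is the strong limit of the finite products of the projections $e$ with $\chi(e)=1$ and $1-e$ with $\chi(e)=0$. Conjugation by $\pi(G)$ therefore permutes these projections. So the intersection $\Hi'$ of their kernels is a closed $G$-invariant subspace, and it is also $\Sigma$-invariant. Item 1 says that $\Hi'=0$.

If $\Hi'\neq 0$, choose a smooth $\eta\in\Hi'$ and a smooth $\psi$ with $\psi(\eta)\neq 0$. The set $\{e\in\E : \psi(e\eta)\neq 0\}$ contains the identity. It is weakly closed by Item 3 of Lemma \ref{smooth}. Decreasing nets of orthogonal projections converge strongly, so by Zorn's lemma this set has a minimal element $e$. Let
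$$a=e\prod_{f\in\E,\ f<e}(1-f),$$
a strong limit of finite products. Each finite product expands as $e$ plus a signed sum of elements of $\E$ strictly below $e$. By minimality, $\psi(a\eta)=\psi(e\eta)\neq 0$. For $f\in\E$, either $fe=e$ and then $fa=a$, or $fe<e$ and then $fa=fea=0$. Thus $a\eta$ is a non-zero vector of $\Hi'$ that lies in a block, which is absurd.

We turn to Item 2. If $\xi\in\Ki$ is non-zero, then $q(g\xi,\xi)\neq 0$ for $g$ near the identity, which forces $g\Ki=\Ki$. Hence $L$ is open, and by Lemma \ref{smooth} the smooth vectors of $\Ki$ are dense in $\Ki$. Since $\pi$ is uniformly bounded, it suffices to treat a non-zero vector $\eta\in\Ki$ fixed by an open subgroup $U\leq L$. We have $f_U\eta=\eta$, and $f_U\in\E$ acts on $\Ki$ as a scalar. So $f_U$ is the identity on $\Ki$, that is, all $U$-orbits in $\Ki$ are relatively compact. Write $L=UFU$ with $F\subseteq L$ finite. Then $L\eta=UF\eta$ is a finite union of such orbits.
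\end{proof}

\begin{proof}[Proof of Theorem \ref{Upper_Intro}]
Choose one block $\Ki$ in each $G$-orbit of blocks, and let $L$ be its stabilizer. By Lemma \ref{blocks}, the strong closure of $\pi(L)_{|\Ki}$ is a compact group. Averaging $q$ over its Haar measure gives an $L$-invariant inner product $p_\Ki$ on $\Ki$. Define $p$ on the block $g\Ki$ by
$$p(g\xi,g\eta)=p_\Ki(\xi,\eta)\qquad(\xi,\eta\in\Ki).$$
By $L$-invariance, this does not depend on the choice of $g$. Declare distinct blocks to be $p$-orthogonal. We obtain a $G$-invariant inner product on the algebraic sum of the blocks.

For $\xi\in\Ki$, the number $p(g\xi,g\xi)$ lies in the closed convex hull of the numbers $q(l\xi,l\xi)$ with $l\in L$. By \eqref{bounds}, each of these is within a factor $c^2$ of $q(g\xi,g\xi)$. Hence $c^{-2}q\leq p\leq c^2q$ on each block. The blocks are orthogonal for both $p$ and $q$, so the same inequalities hold on their sum. By density, $p$ extends to a $G$-invariant inner product on $\Hi$, and \eqref{bounds} gives
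$$c^{-4}\|\xi\|^2\leq p(\xi,\xi)\leq c^4\|\xi\|^2.$$
Write $p(\xi,\eta)=\langle S\xi,S\eta\rangle$ with $S$ positive. Then $S\pi(\cdot)S^{-1}$ is unitary, and $\|S\|,\|S^{-1}\|\leq c^2$.
\end{proof}

\section{Boundaries: Optimality of the exponent}\label{Lower}

In this section, $G$ is any non-amenable non-archimedean group. We build a chain of four subspaces in a unitary representation, such that every translate of each subspace is almost contained in the next one. Rescaling along this chain then produces the required representations. We begin with a paradoxical family of sets.

\begin{lem}\label{paradox}
Let $n\geq 2$ and $0<\delta<1/2$. There are an open subgroup $U$ of infinite index, disjoint subsets $X_1,\dots,X_n$ of $X=G/U$, and finitely supported probability measures $\mu_1,\dots,\mu_n$ on $X$ such that
$$\forall j\leq n,\ \forall g\in G,\quad \mu_j(g^{-1}X_j)\geq 1-\delta.$$
\end{lem}

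\begin{proof}
Let $Z$ be as in Fact \ref{boundary}, and choose distinct points $z_1,\dots,z_n\in Z$. By continuity, there are an open subgroup $U$ and open neighborhoods $O_j$ of $z_j$ such that the sets $UO_j$ are pairwise disjoint. Fix $z_0\in Z$ and put
$$X_j=\{hU : h^{-1}z_0\in UO_j\}.$$
These sets are well defined and disjoint.

Fix $j$ and a continuous function $\phi\colon Z\to[0,1]$ that vanishes outside $O_j$ and equals $1$ at $z_j$. We claim that some convex combination of the functions $z\mapsto\phi(h^{-1}z)$ is greater than $1-\delta$ everywhere. Otherwise, the Hahn--Banach theorem gives a probability measure $\nu$ on $Z$ with $\int\phi(h^{-1}z)\,d\nu(z)\leq 1-\delta$ for all $h\in G$. This is impossible, since the Dirac mass at $z_j$ is a limit of translates of $\nu$.

Thus there is a finitely supported probability measure on $G$ that gives mass at least $1-\delta$ to $\{h : h^{-1}z\in O_j\}$, for every $z\in Z$. Let $\mu_j$ be its image in $X$. Taking $z=g^{-1}z_0$ gives the stated inequality.

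If $X$ were finite, averaging this inequality over the image of $G$ in the symmetric group of $X$ would give $|X_j|>|X|/2$ for all $j$. This contradicts disjointness.
\end{proof}

Let $\lambda$ be the permutation representation of $G$ on $\ell^2(X)$, and let $\rho=\lambda\otimes 1$ act on $\ell^2(X)\otimes\C^k$. If a bounded operator $T$ commutes with $\rho$, then by transitivity there is a $k\times k$ matrix $T_0$ such that
$$\langle T(\delta_x\otimes a),\delta_x\otimes a\rangle=\langle T_0a,a\rangle\qquad(x\in X,\ a\in\C^k).$$

\begin{lem}\label{vectors}
Let $n\geq 2$ and $0<\eps<1$, and take $X,X_1,\dots,X_n$ from Lemma \ref{paradox} with $\delta=\eps^2/2$. For each $j$ there is a finite non-empty orthonormal set $W_j\subseteq\ell^2(X_j)$ with the following properties.
\begin{enumerate}
\item The orthogonal projection $R_j$ onto the span of $W_j$ satisfies $\|\one_{X\setminus X_j}\lambda(g)R_j\|\leq\eps$ for all $g\in G$.
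\item For every $k$, every $a\in\C^k$ and every $T$ commuting with $\rho$,
$$\frac{1}{|W_j|}\sum_{w\in W_j}\langle T(w\otimes a),w\otimes a\rangle=\langle T_0a,a\rangle.$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $F$ be the support of $\mu_j$. By Fact \ref{Neumann}, there are infinitely many $g$ for which the sets $gF$ are pairwise disjoint. Infinitely many of them give the same set $F'=F\cap g^{-1}X_j$, and $\mu_j(F')\geq 1-\delta$. For each $\sigma\in\{-1,1\}^{F'}$, choose a different element $g_\sigma$ among those, and put
$$w_\sigma=\sum_{x\in F'}\sigma(x)\sqrt{\frac{\mu_j(x)}{\mu_j(F')}}\;\delta_{g_\sigma x}.$$
These are unit vectors with disjoint supports contained in $X_j$. Let $W_j$ be the set of all $w_\sigma$.

For every $g$, we have $\|\one_{X\setminus X_j}\lambda(g)w_\sigma\|^2\leq\delta/(1-\delta)\leq\eps^2$. Item 1 follows because the supports are disjoint. For Item 2, the term indexed by $\sigma$ does not change when $w_\sigma$ is replaced by $\lambda(g_\sigma)^{-1}w_\sigma$. After this replacement, averaging over $\sigma$ cancels all off-diagonal terms.
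\end{proof}

\begin{proof}[Proof of Theorem \ref{Lower_Intro}]
The case $c=1$ is trivial. Let $1<t<c$. It suffices to find $\pi$ with $|\pi|\leq c$ and $\Sim(\pi)\geq t^4$. Choose $0<\eps<1$ such that
$$t(1+6\eps)+6\eps t^4\leq c,$$
and an integer $k\geq\eps^{-2}$. Let $(a_j)$ be the standard basis of $\C^k$ and $(b_j)$ the Fourier basis, so that $|\langle a_i,b_j\rangle|=k^{-1/2}\leq\eps$. Apply Lemma \ref{vectors} with $n=2k$, and label the resulting objects $X_j^\pm$, $W_j^\pm$, $R_j^\pm$ for $1\leq j\leq k$. Define orthogonal projections on $\ell^2(X)\otimes\C^k$ by
\begin{align*}
P_4&=\sum_j R_j^+\otimes a_ja_j^*, & P_3&=\sum_j\one_{X_j^+}\otimes a_ja_j^*,\\
1-P_1&=\sum_j R_j^-\otimes b_jb_j^*, & 1-P_2&=\sum_j\one_{X_j^-}\otimes b_jb_j^*.
\end{align*}
The $2k$ sets $X_j^\pm$ are disjoint, so $P_4\leq P_3\leq P_2\leq P_1$. We claim that
\begin{equation}\label{chain}
\|(1-P_i)\rho(g)P_{i+1}\|\leq\eps\qquad(g\in G,\ i=1,2,3).
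\end{equation}
For $i=3$, decompose along the basis $(a_j)$ and use Item 1 of Lemma \ref{vectors}. For $i=1$, take adjoints and argue in the same way with $(b_j)$. For $i=2$, the operator $(1-P_2)\rho(g)P_3\rho(g)^{-1}$ acts on each fiber $\delta_x\otimes\C^k$ as $0$ or as some $b_lb_l^*a_ja_j^*$. Its norm is therefore at most $k^{-1/2}$.

Put $P_0=1$, $P_5=0$ and $E_i=P_i-P_{i+1}$ for $0\leq i\leq 4$. For $z\neq 0$, let $D_z=\sum_i z^iE_i$, and define
$$\pi(g)=D_t\,\rho(g)\,D_t^{-1}.$$

We first bound $|\pi|$. Fix $g\in G$. Taking adjoints in \eqref{chain} shows that $\|E_i\rho(g)E_l\|\leq\eps$ for the six pairs $(i,l)$ with $i\geq l+2$. Let $A$ be obtained from $\rho(g)$ by removing these six terms, so that $\|A\|\leq 1+6\eps$. The function
$$z^{-1}D_zAD_z^{-1}=\sum_{i\leq l+1}z^{i-l-1}E_i\rho(g)E_l$$
is a polynomial in $1/z$. Its norm is at most $1+6\eps$ on the unit circle, where $D_z$ is unitary. By the maximum principle, the same bound holds at $z=t$. Restoring the six terms gives $\|\pi(g)\|\leq t(1+6\eps)+6\eps t^4\leq c$.

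Now suppose that $S\pi(\cdot)S^{-1}$ is unitary. Then $T=D_tS^*SD_t$ commutes with $\rho$. For $w\in W_j^+$, the vector $w\otimes a_j$ lies in the range of $E_4$, so
$$\langle T(w\otimes a_j),w\otimes a_j\rangle\geq t^8\|S^{-1}\|^{-2}.$$
For $w\in W_j^-$, the vector $w\otimes b_j$ lies in the range of $E_0$, so
$$\langle T(w\otimes b_j),w\otimes b_j\rangle\leq\|S\|^2.$$
Average each inequality over $w$ and then over $j$. By Item 2 of Lemma \ref{vectors}, both left-hand sides become $\tr(T_0)/k$. Hence $\|S\|\,\|S^{-1}\|\geq t^4$.
\end{proof}

\section{Examples and non-examples}\label{Examples}

Let $\M$ be a countable $\aleph_0$-categorical structure and $G=\Aut(\M)$. For a finite set $A\subseteq\M$, write $G_A$ for its pointwise stabilizer and $G_{(A)}$ for its setwise stabilizer. The set $A$ is \textit{algebraically closed} if $G_A$ has no finite orbit outside $A$. The structure has \textit{no algebraicity} if all finite sets are algebraically closed. It \textit{weakly eliminates imaginaries} if every open subgroup $U$ satisfies $G_A\leq U\leq G_{(A)}$ for some finite algebraically closed $A$.

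The Boolean algebra of clopen subsets of $2^\N$ weakly eliminates imaginaries, and its finite algebraically closed sets are its finite subalgebras. See \cite{Tru} and \cite[Section~5]{Tsa}.

\begin{prop}\label{examples}
Let $\M$ be either the countable atomless Boolean algebra, or an $\aleph_0$-categorical structure with no algebraicity that weakly eliminates imaginaries. Then $G=\Aut(\M)$ has the relative Neumann property.
\end{prop}

\begin{proof}
Let $Y$ be thin with respect to $V\leq U$. Choose finite algebraically closed sets $A,B$ with $G_A\leq U\leq G_{(A)}$ and $G_B\leq V\leq G_{(B)}$. If $B\subseteq A$, then $V$ contains $G_A$, which has finite index in $U$. So there is $b\in B\setminus A$. Elements of $G$ with a given restriction to $A$ lie in one left coset of $U$. On a left coset of $V$, the image $g(b)$ takes at most $|B|$ values. Thus, for $g\in Y$, the restriction $g_{|A}$ determines $g(b)$ up to a bounded number of possibilities.

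Now let $Y_1,\dots,Y_n$ be thin. Let $(A_i,b_i)$ be the corresponding pairs, and let $r$ be a common bound on the number of possibilities. Fix $m>nr$. We will find a random element $g\in G$, taking finitely many values, such that for each $i$:
\begin{equation}\label{spread}
\text{conditionally on } g_{|A_i}, \text{ every value of } g(b_i) \text{ has probability at most } 1/m.
\end{equation}
Then $g\in Y_i$ with probability at most $r/m<1/n$, so the $Y_i$ do not cover $G$.

Suppose first that $\M$ is the Boolean algebra. Let $C$ be a finite subalgebra containing all the $A_i$ and $b_i$, with $l$ atoms. Partition $2^\N$ into $lm$ non-empty clopen pieces. Distribute the pieces uniformly at random among the atoms of $C$, giving $m$ pieces to each atom. Every outcome defines an embedding of $C$ into $\M$, which we extend to some $g\in G$ by homogeneity. Since $b_i\notin A_i$, some atom $a$ of $A_i$ is split by $b_i$. Say that $a$ contains $u$ atoms of $C$ and that $a\cap b_i$ contains $v$ of them, with $0<v<u$. Given $g_{|A_i}$, the set $g(a)\cap g(b_i)$ is uniformly distributed over $\binom{um}{vm}\geq m$ values. This gives \eqref{spread}.

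Suppose now that $\M$ has no algebraicity. Let $(x_1,\dots,x_l)$ enumerate without repetition the union of the sets $A_i\cup\{b_i\}$. We construct sets $D_1,\dots,D_l$ of size $m$ such that, for each $j$, the product
$$D_1\times\dots\times D_j\times\{x_{j+1}\}\times\dots\times\{x_l\}$$
is contained in the $G$-orbit of $(x_1,\dots,x_l)$. Assume that $D_1,\dots,D_{j-1}$ have been chosen. The tuples in this orbit are injective, so $x_j$ lies outside the finite set $D_1\cup\dots\cup D_{j-1}\cup\{x_{j+1},\dots,x_l\}$. Its orbit under the pointwise stabilizer of that set is therefore infinite, and any $m$ points of this orbit can serve as $D_j$.

Choose a uniformly random tuple in $D_1\times\dots\times D_l$, and let $g\in G$ send $(x_1,\dots,x_l)$ to it. The points $g(x_j)$ are independent and each is uniform over $m$ values. Hence \eqref{spread} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Cantor_Intro}]
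The group $\Homeo(2^\N)$ is transitive on the non-empty proper clopen subsets of $2^\N$. An invariant probability measure would give each of them measure $1/2$, and also measure $1/3$. So this group is not amenable. For all the groups in the statement, Proposition \ref{examples} and Theorem \ref{Upper_Intro} give $s_G(c)\leq c^4$. Theorem \ref{Lower_Intro} gives the reverse inequality.
\end{proof}

On separable Hilbert spaces, the continuity assumption can be removed.

\begin{coro}
Let $\pi$ be a morphism of abstract groups from $\Homeo(2^\N)$ to the invertible operators on a separable Hilbert space, with $|\pi|<\infty$. Then $\Sim(\pi)\leq|\pi|^4$.
\end{coro}

\begin{proof}
The morphism takes values in the linear isometry group of the separable Banach space $(\Hi,\|\cdot\|_G)$, which is Polish in the strong operator topology. Rosendal and Solecki \cite{RS} proved that every morphism from $\Homeo(2^\N)$ to a separable topological group is continuous. So Theorem \ref{Cantor_Intro} applies.
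\end{proof}

We end with the groups that act on sparse graphs.

\begin{proof}[Proof of Theorem \ref{Sparse_Intro}]
Let $X$ be the vertex set, and fix an orientation with out-degrees at most $r$. Following \cite{EHN}, we first find an edge $\{x_0,y_0\}$ such that the orbits $G_{x_0}y_0$ and $G_{y_0}x_0$ are both infinite.

Let $\acl(x)$ be the union of the finite orbits of $G_x$ on $X$. By Roelcke-precompactness, $G_x$ has finitely many orbits on $X$, so $\acl(x)$ is finite. Its size depends only on the $G$-orbit of $x$. Also, $x\in\acl(y)$ implies $\acl(x)\subseteq\acl(y)$. Choose $x_0$ with $|\acl(x_0)|$ maximal, and a neighbor $y_0\notin\acl(x_0)$. Then $x_0\notin\acl(y_0)$, since otherwise $\acl(y_0)$ would strictly contain $\acl(x_0)$.

Let $\lambda$ be the permutation representation on $\ell^2(X)$. Define $B$ on finitely supported functions by $B\delta_x=\sum_{x\to y}\delta_y$. Then $\lambda(g)B\lambda(g)^{-1}$ is the analogous operator for the translated orientation. The non-zero entries of $B-\lambda(g)B\lambda(g)^{-1}$ are equal to $\pm1$, and they come from the edges on which the two orientations disagree. At each of its endpoints, such an edge is outgoing for one of the two orientations. Hence every row and every column has at most $2r$ non-zero entries. By the Schur test,
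$$D(g)=B\lambda(g)-\lambda(g)B$$
extends to an operator of norm at most $2r$. Since $D(gh)=D(g)\lambda(h)+\lambda(g)D(h)$, the formula
$$\pi(g)=\begin{pmatrix}\lambda(g)&D(g)\\0&\lambda(g)\end{pmatrix}$$
defines a uniformly bounded representation on $\ell^2(X)\oplus\ell^2(X)$. It is strongly continuous because each basis vector has an open stabilizer.

Suppose that $\pi$ is unitarizable. Then the first summand has a closed invariant complement. This complement has the form $\{(T\xi,\xi)\}$ for a bounded operator $T$, and its invariance means that $D(g)=T\lambda(g)-\lambda(g)T$. Consequently, the kernel
$$\kappa(x,y)=\langle(B-T)\delta_x,\delta_y\rangle$$
is $G$-invariant. The function $\kappa(x_0,\cdot)$ is square-summable and constant on the infinite set $G_{x_0}y_0$, so $\kappa(x_0,y_0)=0$. On the other hand, all but at most $r$ vertices $x$ of the infinite set $G_{y_0}x_0$ satisfy $x\to y_0$, and $x\mapsto\langle T\delta_x,\delta_{y_0}\rangle$ is square-summable. Since $\kappa(\cdot,y_0)$ is constant on that set, $\kappa(x_0,y_0)=1$. This is a contradiction.
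\end{proof}

\begin{rem}
In the last proof, $G$ is the union of the two thin sets $\{g : gx_0\to gy_0\}$ and $\{g : gy_0\to gx_0\}$. Theorem \ref{Sparse_Intro} is thus a partial converse to Theorem \ref{Upper_Intro}. We do not know whether every unitarizable Roelcke-precompact non-archimedean Polish group has the relative Neumann property. Our counterexamples also leave Dixmier's problem open for locally compact groups (see \cite{GM}), since a locally compact Roelcke-precompact group is compact.
\end{rem}

\begin{thebibliography}{BBMN76}

\bibitem[BBMN76]{BBMN} B.\,J. Birch, R.\,G. Burns, S. Oates Macdonald and P.\,M. Neumann, \emph{On the orbit-sizes of permutation groups containing elements separating finite subsets}, Bull. Austral. Math. Soc. \textbf{14} (1976).

\bibitem[BF91]{BF} M. Bo\.zejko and G. Fendler, \emph{Herz--Schur multipliers and uniformly bounded representations of discrete groups}, Arch. Math. \textbf{57} (1991).

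\bibitem[BIT18]{BIT} I. Ben Yaacov, T. Ibarluc\'ia and T. Tsankov, \emph{Eberlein oligomorphic groups}, Trans. Amer. Math. Soc. \textbf{370} (2018).

\bibitem[BJM89]{BJM} J.\,F. Berglund, H.\,D. Junghenn and P. Milnes, \emph{Analysis on semigroups}, Wiley, New York, 1989.

\bibitem[Day50]{Day} M.\,M. Day, \emph{Means for the bounded functions and ergodicity of the bounded representations of semi-groups}, Trans. Amer. Math. Soc. \textbf{69} (1950).

\bibitem[Dix50]{Dix} J. Dixmier, \emph{Les moyennes invariantes dans les semi-groupes et leurs applications}, Acta Sci. Math. (Szeged) \textbf{12} (1950).

\bibitem[dLG61]{dLG} K. de Leeuw and I. Glicksberg, \emph{Applications of almost periodic compactifications}, Acta Math. \textbf{105} (1961).

\bibitem[EHN19]{EHN} D.\,M. Evans, J. Hubi\v{c}ka and J. Ne\v{s}et\v{r}il, \emph{Automorphism groups and Ramsey properties of sparse graphs}, Proc. Lond. Math. Soc. \textbf{119} (2019).

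\bibitem[EM09]{EM} I. Epstein and N. Monod, \emph{Nonunitarizable representations and random forests}, Int. Math. Res. Not. (2009).

\bibitem[Gla76]{Gla} S. Glasner, \emph{Proximal flows}, Lecture Notes in Math. \textbf{517}, Springer, 1976.

\bibitem[GM17]{GM} M. Gheysens and N. Monod, \emph{Fixed points for bounded orbits in Hilbert spaces}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{50} (2017).

\bibitem[JT22]{JT} C. Jahel and T. Tsankov, \emph{Invariant measures on products and on the space of linear orders}, J. \'Ec. polytech. Math. \textbf{9} (2022).

\bibitem[KS12]{KS} A.\,S. Kechris and M. Soki\'c, \emph{Dynamical properties of the automorphism groups of the random poset and random distributive lattice}, Fund. Math. \textbf{218} (2012).

\bibitem[Meg01]{Meg} M. Megrelishvili, \emph{Every semitopological semigroup compactification of the group $H_+[0,1]$ is trivial}, Semigroup Forum \textbf{63} (2001).

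\bibitem[MO10]{MO} N. Monod and N. Ozawa, \emph{The Dixmier problem, lamplighters and Burnside groups}, J. Funct. Anal. \textbf{258} (2010).

\bibitem[Neu54]{Neu} B.\,H. Neumann, \emph{Groups covered by permutable subsets}, J. London Math. Soc. \textbf{29} (1954).

\bibitem[OAI26]{OAI} OpenAI, \emph{Unitarizability implies amenability for discrete groups}, preprint, September 23, 2026, \url{github.com/openai/math}.

\bibitem[Pis99]{Pis99} G. Pisier, \emph{The similarity degree of an operator algebra}, St. Petersburg Math. J. \textbf{10} (1999).

\bibitem[Pis05]{Pis05} G. Pisier, \emph{Are unitarizable groups amenable?}, Infinite groups: geometric, combinatorial and dynamical aspects, Progr. Math. \textbf{248}, Birkh\"auser, 2005.

\bibitem[RS07]{RS} C. Rosendal and S. Solecki, \emph{Automatic continuity of homomorphisms and fixed points on metric compacta}, Israel J. Math. \textbf{162} (2007).

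\bibitem[Tru89]{Tru} J.\,K. Truss, \emph{Infinite permutation groups II. Subgroups of small index}, J. Algebra \textbf{120} (1989).

\bibitem[Tsa12]{Tsa} T. Tsankov, \emph{Unitary representations of oligomorphic groups}, Geom. Funct. Anal. \textbf{22} (2012).

\end{thebibliography}

\end{document}
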